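\documentclass{amsart}

\usepackage{a4wide}
\usepackage{url}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{lem}{Lemma}
\newtheorem*{theo*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}

\title{The largest counting function of a sequence with Property P}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of positive integers has Property P if none of its elements divides the sum of two larger ones. We determine how large the counting function of such a set can be for all large $x$, up to a factor $\exp(O((\log\log\log x)^2/\log\log\log\log x))$. In particular, the best possible growth is $x/(\log x)^{\xi+2+o(1)}$, where $\xi=\xi(x)$ is defined by $(\xi/\log 2)^{\xi}=\log\log x$.
\end{abstract}

\maketitle

\section{Introduction}

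A set $A\subset\mathbb N$ has \emph{Property P} if there are no $a<b<c$ in $A$ with $a\mid b+c$. The notion is due to Erd\H{o}s and S\'ark\"ozy~\cite{ES}. They showed that the counting function $A(x)$ of such a set is $o(x)$, and that $A(x)/x$ may tend to $0$ arbitrarily slowly along a sparse sequence of $x$. They also asked how large $A(x)$ can be for \emph{all} large $x$. Their example, the squares of the primes $p\equiv3\bmod 4$, has order $\sqrt x/\log x$. Elsholtz and Planitzer~\cite{EP} raised this to
$$A(x)\gg\frac{\sqrt x}{\sqrt{\log x}\,(\log_2x)^2(\log_3x)^2},$$
where $\log_k$ is the $k$-fold logarithm. For sets of pairwise coprime integers, the work of Schoen~\cite{Schoen} and Baier~\cite{Baier} gives $A(x)\ll x^{2/3}/\log x$ infinitely often. The finite problem, with $b=c$ allowed, was settled by Bedert~\cite{Bedert}.

In 2026 a formal proof search by Tsoukalas et al.~\cite{Tsoukalas} produced much denser sets, with $A(x)\ge x^{1-\varepsilon}$. The construction was simplified and strengthened in the discussion of Problem~12 at~\cite{Bloom}, notably by Sothanaphan and Tao, with the result
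$$A(x)\ge\frac{x}{(\log x)^{O(\log_3x)}}.$$
To our knowledge this is the best bound on record. In the other direction, the question of Erd\H{o}s and S\'ark\"ozy whether $\sum_{a\in A}1/a$ must converge remained open (cf.~\cite{AB,Bloom}).

We give a denser construction and an upper bound which agrees with it up to a factor much smaller than any power of $\log x$. The common main term is defined by
\begin{equation}\label{FLambda}
F(\sigma)=\sum_p\max\left\{0,\log\frac{2^{-\sigma}}{1-p^{-\sigma}}\right\},\qquad
\Lambda(L)=\max_{0<\sigma\le1}\frac{L-F(\sigma)}{\sigma}.
\end{equation}
For each $\sigma>0$ the sum has only finitely many non-zero terms.

\begin{theo*}
There is an absolute constant $C$ for which the following holds.
\begin{enumerate}[(i)]
\item The set $S$ constructed below has Property P, and for all large $x$
$$S(x)\ge x\exp\left(-\Lambda(\log_2x)-C\frac{(\log_3x)^2}{\log_4x}\right).$$
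\item If $A$ has Property P, then for all $x$ outside a set of logarithmic density $0$
$$A(x)\le x\exp\left(-\Lambda(\log_2x)+C\frac{(\log_3x)^2}{\log_4x}\right).$$
\end{enumerate}
\end{theo*}

The set $S$ also avoids $a\mid b+c$ with $a<b=c$, so the Theorem holds under either convention. Inserting the estimate for $\Lambda$ from Lemma~\ref{LambdaSize} gives the optimal exponent of $\log x$ up to $o(1)$.

\begin{cor*}
Define $\xi=\xi(x)$ by $(\xi/\log2)^\xi=\log_2x$, so that $\xi\sim\log_3x/\log_4x$. Then
$$S(x)\ge\frac{x}{(\log x)^{\xi+2+O(1/\log_4x)}}.$$
For no $\varepsilon>0$ is there a set with Property P and $A(x)\ge x/(\log x)^{\xi+2-\varepsilon}$ for all large $x$.
\end{cor*}

We do not determine the exact order of magnitude: the factor between (i) and (ii) is $(\log_2x)^{O(\log_3x/\log_4x)}$, which is unbounded.

To describe $S$, let $q_1<q_2<\ldots$ be the odd primes. A \emph{word} is a finite sequence $\alpha=(\alpha_1,\ldots,\alpha_n)$ of non-negative integers. Let $\mathcal C(\alpha)$ be the set of $b\in\mathbb N$ such that, for each $j\le n$, the quotient $b/q_j^{\alpha_j}$ is an integer congruent to one of $1,\ldots,(q_j-1)/2$ modulo $q_j$. We put
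\begin{equation}\label{SDef}
S=\bigcup_{k\ge k_0}S_k,\qquad S_k=\mathcal C(\alpha^{(k)})\cap\left((3/2)^k,(3/2)^{k+1}\right],
\end{equation}
for a lexicographically decreasing sequence of words $\alpha^{(k)}$, chosen in Section~\ref{SCount}. Each prime used costs a factor of about $2$ in density, and each unit of its exponent costs a factor $p$. This is the origin of the local factor $2^{-\sigma}/(1-p^{-\sigma})$ in \eqref{FLambda}.

Short intervals with congruence conditions already occur in~\cite{ES}. Separating the intervals by codewords written into residues is the idea behind~\cite{Tsoukalas,Bloom}. Our `markers' play the part of the indicator factors in~\cite{EP} and in the primitive sets of Martin and Pomerance~\cite{MP}. The words are counted by the saddle point method, as for smooth numbers~\cite{HT}.

For (ii), we attach to every dyadic interval in which $A$ is dense a set of smooth numbers, and show that these sets are large and overlap little. This is modelled on set-pair inequalities such as Tuza's~\cite{Tuza}. The main new ingredient is Lemma~\ref{Key}, which recovers the local factors of \eqref{FLambda} without any loss. It starts from the induction behind Pajor's form of the Sauer--Shelah lemma~\cite{Pajor}. Primes of medium size are handled with sunflowers~\cite{ER} and a spreadness argument as in~\cite{ALWZ}. Large primes are handled with the large sieve, which Schoen and Baier used in the coprime case.

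\section{Notation}

The letter $p$ denotes a prime, $v_p(n)$ is the exponent of $p$ in $n$, and $\Omega(n)$ counts prime factors with multiplicity. An integer is $y$-smooth if it has no prime factor above $y$. The $y$-smooth part of $n$ is its largest $y$-smooth divisor. Implied constants are absolute. A set $\mathcal E\subset[1,\infty)$ has logarithmic density $0$ if $\int_{\mathcal E\cap[1,X]}\mathrm dx/x=o(\log X)$.

For words we write $\alpha\succ\beta$ if they differ at some position that both possess, and $\alpha_j>\beta_j$ at the first such position $j$. The \emph{weight} of a word of length $n$ is
$$\|\alpha\|=2^n\prod_{j\le n}q_j^{\alpha_j}.$$
The set $\mathcal C(\alpha)$ is periodic modulo $\prod_jq_j^{\alpha_j+1}$. Since $q_j\ge j+1$, its density is
\begin{equation}\label{density}
\frac1{\|\alpha\|}\prod_{j\le n}\left(1-\frac1{q_j}\right)\ge\frac1{(n+1)\|\alpha\|}.
\end{equation}

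\section{Decreasing words give Property P}

\begin{lem}\label{PropP}
If $\alpha^{(k)}\succ\alpha^{(k+1)}$ for all $k\ge k_0$, then the set \eqref{SDef} contains no $a<b\le c$ with $a\mid b+c$.
\end{lem}

\begin{proof}
If $\alpha\succ\beta$ is decided at position $j$ and $\beta\succ\gamma$ at position $j'$, then $\alpha\succ\gamma$ is decided at $\min\{j,j'\}$. In particular $\succ$ is transitive.

Let $a\in S_k$, $b\in S_l$, $c\in S_m$, so $k\le l\le m$. If $k=m$, then $2a<b+c<3a$. Otherwise let $j$ be the first position at which $\alpha^{(k)}$ and $\alpha^{(m)}$ differ, and let $q=q_j$. By the first paragraph, $\alpha^{(l)}$ has length at least $j$, and
$$v_q(a)>v_q(c),\qquad v_q(b)\ge v_q(c).$$
Put $g=v_q(c)$. Modulo $q$, the quotient $c/q^g$ lies in $[1,(q-1)/2]$ and $b/q^g$ lies in $[0,(q-1)/2]$. Hence $v_q(b+c)=g<v_q(a)$.
\end{proof}

\section{Products of small primes}

For $0<s\le1$ put $y(s)=(1-2^{-s})^{-1/s}$. The term of $F(s)$ belonging to $p$ is positive exactly when $p<y(s)$.

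\begin{lem}\label{LambdaSize}
Let $L$ be large and $(\xi/\log2)^\xi=L$, so that $\xi\sim\log L/\log_2L$. The maximum defining $\Lambda(L)$ exists, and if it is attained at $\sigma$, then
$$\frac{\Lambda(L)}L=\xi+2+O\left(\frac1{\log\xi}\right),\qquad\frac1\sigma=\xi+2+O\left(\frac1{\log\xi}\right),\qquad y(\sigma)\asymp L\xi^2.$$
Moreover, for $L\le L'\le2L$,
\begin{equation}\label{Lipschitz}
0\le\Lambda(L')-\Lambda(L)\ll(L'-L)\frac{\log L}{\log_2L}.
\end{equation}
\end{lem}

\begin{proof}
Let $w=1/s$ be large and $y=y(s)$. From $1-2^{-s}=(1+O(s))s\log2$ we get $y\asymp(w/\log2)^w$ and $y^s\asymp w$. Since $2^{-s}=1-y^{-s}$,
$$wF(s)=w\sum_{p\le y}\log\frac{1-y^{-s}}{1-p^{-s}}=\int_2^y\frac{\pi(v)}{v(v^s-1)}\,\mathrm dv.$$
The range $v\le\sqrt y$ contributes $O(w\sqrt y)$. In the remaining range the integrand has order $v^{-s}/\log y$ by Chebyshev's bounds. Thus
$$wF(1/w)\asymp\frac{y^{1-s}}{\log y}\asymp H(w):=\frac{(w/\log2)^w}{w^2\log w}.$$
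We have $H(\xi+2)\asymp L/\log\xi$, and $(\log H)'(w)\ge\log\xi$ for $w\ge\xi$.

Now $\Lambda(L)$ is the maximum of the continuous function $G(w)=wL-wF(1/w)$ on $w\ge1$. Write $w=\xi+2+\beta/\log\xi$. The estimates above give, for some absolute $c>0$,
$$\frac{G(w)}L-\xi-2\ \begin{cases}\ge-O(1/\log\xi)&\text{if }\beta=0,\\ \le\beta/\log\xi&\text{if }\beta\le0,\\ \le(\beta-ce^\beta)/\log\xi&\text{if }\beta\ge0.\end{cases}$$
So the maximum exists and is attained only where $\beta=O(1)$. The three estimates follow. Finally, $\Lambda$ is increasing, and if $\sigma'$ is a maximiser for $L'$, then $\Lambda(L')\le\Lambda(L)+(L'-L)/\sigma'$. This gives \eqref{Lipschitz}.
\end{proof}

A \emph{marker} of order $h\ge1$ is a word of length $2h$ which consists of $h-1$ zeros, then a one, and then $h$ entries from $\{0,\ldots,h-1\}$. There are $h^h$ of them. List the markers of order $1,2,\ldots$ in turn, those of the same order decreasingly. This gives a sequence
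$$\mathfrak m_1\succ\mathfrak m_2\succ\ldots,$$
in which $\mathfrak m_i$ has order at most $(1+o(1))\log i/\log_2i$.

We need the Berry--Esseen theorem~\cite[\S XVI.5]{Feller}.

\begin{lemA}
Let $X=\sum_jX_j$ be a finite sum of independent random variables, with variance $V>0$. The distribution function of $(X-\mathbb EX)/\sqrt V$ differs from the standard normal one by $O(V^{-3/2}\sum_j\mathbb E|X_j-\mathbb EX_j|^3)$, uniformly.
\end{lemA}

\begin{lem}\label{Words}
There is an absolute constant $C_0>0$ with the following property. Let $L$ be large and let $\mathfrak m$ be a marker of order $h\le2\log L/\log_2L$. Then for some $n\le L^2$ there are at least $e^LL^{-C_0}$ words $\alpha$ of length $n$ which begin with $\mathfrak m$ and satisfy
$$\log\|\alpha\|\le\Lambda(L)+O\left(\frac{(\log L)^2}{\log_2L}\right).$$
\end{lem}

\begin{proof}
Let $\sigma$ be a maximiser for $\Lambda(L)$, let $y=y(\sigma)$, and let $n=\pi(y)-1$ be the number of odd primes up to $y$. By Lemma~\ref{LambdaSize}, $1/\sigma\sim\log L/\log_2L$ and $n=L^{1+o(1)}$.

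The function $s\mapsto F(s)+s\Lambda(L)$ is at least $L$ on $(0,1]$, with equality at the interior point $\sigma$. So its left derivative at $\sigma$ is at most $0$ and its right derivative is at least $0$. The one-sided derivatives of $F$ at $\sigma$ equal $-\sum(\log2+\log p/(p^\sigma-1))$, summed over $p\le y$ and over $p<y$ respectively. As $\log p/(p^\sigma-1)\le1/\sigma$, it follows that
\begin{equation}\label{saddle}
\pi(y)\log2+\sum_{p\le y}\frac{\log p}{p^\sigma-1}=\Lambda(L)+O(1/\sigma).
\end{equation}

Extend $\mathfrak m$ to a random word $\alpha$ of length $n$ by choosing the entries $\alpha_j$, $2h<j\le n$, independently, with $\mathbb P(\alpha_j=g)=(1-\rho_j)\rho_j^g$, where $\rho_j=q_j^{-\sigma}$. Put
$$X_j=\alpha_j\log q_j,\qquad X=\sum_{2h<j\le n}X_j,\qquad Z=\prod_{2h<j\le n}(1-\rho_j)^{-1}.$$
Each word occurs with probability $e^{-\sigma X}/Z$. We have left out $2h+1$ of the primes $p\le y$. Each of them has $\log p/(p^\sigma-1)\le1/\sigma$ and $-\log(1-p^{-\sigma})\ll\log_2L$. Hence, by \eqref{saddle} and \eqref{FLambda},
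\begin{equation}\label{mean}
\mathbb EX=\Lambda(L)-\pi(y)\log2+O(h/\sigma),\qquad\log Z=F(\sigma)+\sigma\pi(y)\log2+O(\log L).
\end{equation}
Since $F(\sigma)+\sigma\Lambda(L)=L$, we obtain
\begin{equation}\label{entropy}
\log Z+\sigma\,\mathbb EX=L+O(\log L).
\end{equation}

The variance of $\alpha_j$ is $\rho_j/(1-\rho_j)^2$, and $\mathbb E|\alpha_j-\mathbb E\alpha_j|^3\le2\mathbb E\alpha_j^3\le12\rho_j/(1-\rho_j)^3$. Also $\log q_j/(1-\rho_j)\le\log y+1/\sigma\ll\log L$, and $\rho_j\ge y^{-\sigma}\gg\sigma$. So the variance $V$ of $X$ satisfies
$$V=L^{1+o(1)},\qquad\sum_j\mathbb E|X_j-\mathbb EX_j|^3\ll V\log L.$$
By Lemma~A, for a sufficiently large absolute constant $C_1$,
$$\mathbb P\bigl(|X-\mathbb EX|\le C_1\log L\bigr)\ge V^{-1/2}\ge1/L.$$
By \eqref{entropy}, each word in this event has probability at most $e^{-L+O(\log L)}$. There are therefore at least $e^LL^{-C_0}$ such words. For each of them, \eqref{mean} gives
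$$\log\|\alpha\|\le n\log2+h^2\log q_{2h}+X\le\Lambda(L)+O\bigl(h^2\log(2h)+h/\sigma+\log L\bigr).$$
The error term is $O((\log L)^2/\log_2L)$.
\end{proof}

\section{The counting function of $S$}\label{SCount}

\begin{proof}[Proof of the Theorem, part (i)]
Let $i_0$ be large and $k_0=2^{i_0}$. For $i\ge i_0$ apply Lemma~\ref{Words} with $\mathfrak m=\mathfrak m_i$ and $L=L_i=i\log2+2C_0\log i$. As $L_i\le i$, it provides at least $2^i$ words. Take the $2^i$ of smallest weight, and label them in decreasing lexicographic order as $\alpha^{(k)}$, $2^i\le k<2^{i+1}$. Since the markers decrease, the whole sequence $\alpha^{(k)}$ decreases. By Lemma~\ref{PropP}, the set $S$ has Property P.

For large $x$ choose $k$ with $(3/2)^{k+1}\le x<(3/2)^{k+2}$, and $i$ with $2^i\le k<2^{i+1}$. Then $L_i=\log_2x+O(\log_3x)$, so Lemma~\ref{Words} and \eqref{Lipschitz} give
$$\log\|\alpha^{(k)}\|\le\Lambda(\log_2x)+O\left(\frac{(\log_3x)^2}{\log_4x}\right).$$
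The word $\alpha^{(k)}$ has length at most $L_i^2$. Hence the period of $\mathcal C(\alpha^{(k)})$ is at most $\exp(L_i^3)=x^{o(1)}$, while the interval defining $S_k$ has length at least $2x/9$. By \eqref{density},
$$S(x)\ge|S_k|\gg\frac{x}{L_i^2\,\|\alpha^{(k)}\|},$$
which proves (i).
\end{proof}

\section{Opposite residues and sunflowers}

This section contains the combinatorial tools for the upper bound.

\begin{lem}\label{Opposite}
For $1\le j\le n$ let $X_j$ be a finite non-empty subset of an abelian group, with $X_j=-X_j$. For $R\subset\prod_jX_j$ let $\mathcal N(R)$ be the family of all $J\subset\{1,\ldots,n\}$ for which there are $r,r'\in R$, possibly equal, with $r_j+r_j'=0$ for all $j\in J$. Then
$$\frac{|\mathcal N(R)|}{2^n}\ge\frac{|R|}{\prod_j|X_j|}.$$
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $R^0$ be the projection of $R$ to the first $n-1$ coordinates. Let $R^1\subset R^0$ consist of the points whose fibre in $R$ has more than $|X_n|/2$ elements. Then $|R|\le(|R^0|+|R^1|)|X_n|/2$.

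Clearly $\mathcal N(R^0)\subset\mathcal N(R)$. If $J\in\mathcal N(R^1)$, then $J\cup\{n\}\in\mathcal N(R)$, because any subset of $X_n$ with more than $|X_n|/2$ elements meets the negative of any other such subset. Hence $|\mathcal N(R)|\ge|\mathcal N(R^0)|+|\mathcal N(R^1)|$, and the claim follows.
\end{proof}

For $0<\sigma\le1$ and $z\ge2$ define a measure $\mu$ on the $z$-smooth positive integers by
$$\mu(W)=\prod_{p\le z}\mu_p(v_p(W)),\qquad\mu_p(g)=\theta_pp^{-\sigma g},\qquad\theta_p=\max\{2^{-\sigma},1-p^{-\sigma}\}.$$
Its total mass is
\begin{equation}\label{mass}
\prod_{p\le z}\frac{\theta_p}{1-p^{-\sigma}}\le e^{F(\sigma)}.
\end{equation}

\begin{lem}\label{Key}
Let $E\in\mathbb N$ and $D=\prod_{p\le z}p^E$. Let $R$ be a set of residue classes modulo $D$, none of which is divisible by $p^E$ for any $p\le z$. Let $\mathcal W(R)$ be the set of $z$-smooth $W$ for which there are $r,r'\in R$ with
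$$\gcd(r,D)=\gcd(r',D),\qquad\gcd(r,D)\mid W,\qquad\gcd(W,D)\mid r+r'.$$
Then $\mu(\mathcal W(R))\ge(|R|/D)^\sigma$.
\end{lem}

\begin{proof}
On $\mathcal Y=\mathbb Z_{\ge0}\times\{0,1\}$ define probability measures $\nu_p(g,\epsilon)=\frac12(1-1/p)p^{-g}$. Put
$$\Gamma(g,0)=\{g\},\qquad\Gamma(g,1)=\{g,g+1,\ldots\}.$$
Extend $\Gamma$ to tuples by taking Cartesian products, and to sets of tuples by taking unions. We claim that for every finite non-empty set $\mathcal P$ of primes and every finite $Y\subset\mathcal Y^{\mathcal P}$,
\begin{equation}\label{tensor}
\mu_{\mathcal P}(\Gamma(Y))\ge\nu_{\mathcal P}(Y)^\sigma,
\end{equation}
where $\mu_{\mathcal P}$ and $\nu_{\mathcal P}$ are the product measures.

First let $\mathcal P=\{p\}$. Let $f$ be the least $g$ with $(g,1)\in Y$. If there is none, put $f=\infty$ and $p^{-f}=0$. Let $I=\{g<f:(g,0)\in Y\}$. Then $\Gamma(Y)=I\cup\{g:g\ge f\}$. The two lower bounds for $\theta_p$ and the subadditivity of $x^\sigma$ give
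$$\mu_p(\Gamma(Y))\ge\sum_{g\in I}\left(\frac{p^{-g}}2\right)^\sigma+(p^{-f})^\sigma\ge\left(\sum_{g\in I}\frac{p^{-g}}2+p^{-f}\right)^\sigma\ge\nu_p(Y)^\sigma.$$

Now let $\mathcal P=\{p\}\cup\mathcal P'$ with $p\notin\mathcal P'$, and assume \eqref{tensor} for $\mathcal P'$. For $x\in\mathcal Y$ let $Y_x\subset\mathcal Y^{\mathcal P'}$ be the fibre of $Y$ over $x$, and put $\phi(x)=\nu_{\mathcal P'}(Y_x)^\sigma$. If $g\in\Gamma(x)$, then the fibre of $\Gamma(Y)$ over $g$ contains $\Gamma(Y_x)$, and so has measure at least $\phi(x)$. By the one-prime case and Minkowski's inequality in $L^{1/\sigma}(\nu_p)$,
\begin{align*}
\mu_{\mathcal P}(\Gamma(Y))&\ge\sum_g\mu_p(g)\max_{x:\,g\in\Gamma(x)}\phi(x)=\int_0^\infty\mu_p\bigl(\Gamma(\{\phi>\tau\})\bigr)\,\mathrm d\tau\\
&\ge\int_0^\infty\|1_{\{\phi>\tau\}}\|_{1/\sigma}\,\mathrm d\tau\ge\|\phi\|_{1/\sigma}=\nu_{\mathcal P}(Y)^\sigma.
\end{align*}
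This proves \eqref{tensor}.

Take $\mathcal P=\{p\le z\}$. For each $d$ occurring as $\gcd(r,D)$ with $r\in R$, let $R(d)$ be the set of these $r$. By the Chinese remainder theorem, $R(d)\subset\prod_pX_p$, where $X_p$ consists of the $(1-1/p)p^{E-v_p(d)}$ classes modulo $p^E$ of valuation $v_p(d)$. Let $Y$ be the set of all tuples $(v_p(d),1_{p\in J})_{p\le z}$ with $J\in\mathcal N(R(d))$. By Lemma~\ref{Opposite}, the tuples belonging to $d$ have $\nu_{\mathcal P}$-measure at least $|R(d)|/D$. Thus $\nu_{\mathcal P}(Y)\ge|R|/D$.

An element of $\Gamma(Y)$ is the exponent vector of a number $W=dw$, where $w$ is composed of primes from some $J\in\mathcal N(R(d))$. Let $r,r'\in R(d)$ be witnesses for $J$. Then $d\mid r+r'$, and $p^E\mid r+r'$ for $p\in J$. So $\gcd(W,D)\mid r+r'$ and $W\in\mathcal W(R)$. The lemma now follows from \eqref{tensor}.
\end{proof}

The next lemma is the sunflower lemma of Erd\H{o}s and Rado~\cite{ER}, in a form that allows repetitions.

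\begin{lem}\label{Sunflower}
Let $\kappa\ge1$ and $s\ge0$ be integers. Any list of more than $s!\,\kappa^{s+1}$ positive integers $g$ with $\Omega(g)=s$ has $\kappa+1$ terms of the form $\ell f_0,\ldots,\ell f_\kappa$ with pairwise coprime $f_0,\ldots,f_\kappa$.
\end{lem}

\begin{proof}
This is clear for $s=0$. For $s\ge1$ take a maximal sublist of pairwise coprime terms. If it has more than $\kappa$ terms, we are done. Otherwise one of its at most $\kappa s$ prime factors divides more than $(s-1)!\,\kappa^s$ terms of the list. Divide these terms by that prime and use induction.
\end{proof}

\section{The counting function of an arbitrary set with Property P}

Let $A$ have Property P, and put $A_k=A\cap(2^k,2^{k+1}]$ for $k\ge0$. We call $k$ a \emph{scale}. Throughout, $t$ is an integer exceeding a large absolute constant, and
$$T=e^t,\qquad Q=e^{t^3}.$$
A scale $k$ is \emph{dense} if $|A_k|\ge2^k/T$. Part (ii) of the Theorem will follow from this bound.

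\begin{prop*}
For $1/\log t\le\sigma\le1$ there are at most $t^6e^{\sigma t+F(\sigma)}$ dense scales.
\end{prop*}

We first remove the primes above $Q$, using the large sieve~\cite{MV}.

\begin{lemB}
If the complex numbers $c_n$ are supported on $M$ consecutive integers and $Y\ge1$, then
$$\sum_{q\le Y}\sum_{\substack{h\bmod q\\ \gcd(h,q)=1}}\Bigl|\sum_nc_ne^{2\pi ihn/q}\Bigr|^2\le(M+Y^2)\sum_n|c_n|^2.$$
\end{lemB}

Call a positive integer $u\le2^j$ \emph{rich at scale $j$} if there are at least $2^j/(uT^2)$ integers $m$ with $um\in A_j$ and no prime factor $\le Q$. Call a residue class modulo $u$ \emph{thick at scale $k$} if it contains at least $e^{-3t^2}2^k/u$ elements of $A_k$.

\begin{lem}\label{Rich}
If $u$ is rich at scale $j$ and $k\ge j+t^3$, then there is no $r$ such that the classes $r$ and $-r$ modulo $u$ are both thick at scale $k$.
\end{lem}

\begin{proof}
Suppose there is. Put $X=2^j/u$ and $N=2^k/u$, and let $\mathcal M\subset(X,2X]$ be the set of $m$ in the definition of richness. The sets $B_\pm=\{x\in\mathbb Z:\pm r+ux\in A_k\}$ each lie in at most $2N$ consecutive integers and have at least $e^{-3t^2}N$ elements. With $f_\pm(\vartheta)=\sum_{x\in B_\pm}e^{2\pi i\vartheta x}$ we have
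$$\Sigma:=\sum_{m\in\mathcal M}m\,\#\{(x,x')\in B_+\times B_-:m\mid x+x'\}=\sum_{m\in\mathcal M}\sum_{q\mid m}\sum_{\substack{h\bmod q\\ \gcd(h,q)=1}}f_+(h/q)f_-(h/q).$$
The terms with $q=1$ contribute at least $XN^2e^{-6t^2-2t}$.

All other $q$ lie in $(Q,2X]$. Split them into ranges $Y<q\le2Y$ with $Y=2^iQ<2X$. Such a $q$ divides at most $2X/Y$ elements of $\mathcal M$. By the Cauchy--Schwarz inequality and Lemma~B, the total contribution of $q>1$ is
$$\ll\sum_Y\frac XY(N+Y^2)N\ll XN^2\left(\frac1Q+\frac XN\right)\ll XN^22^{-t^3}.$$
The at most $2N$ pairs with $r+ux=-r+ux'$ contribute $O(X^2N)=O(XN^22^{-t^3})$ to $\Sigma$.

So some $m\in\mathcal M$ divides $x+x'$ for a pair for which $b=r+ux$ and $c=-r+ux'$ are distinct. Then $um\in A_j$ divides $b+c$, where $b,c\in A_k$. This contradicts Property P.
\end{proof}

\begin{proof}[Proof of the Proposition]
Put
$$U=e^{t^5},\quad z=t^{26/\sigma},\quad\lambda=t^{13},\quad\kappa=10t,\quad D=\prod_{p\le z}p^{2t^2},\quad k_1=\exp(52(\log t)^2).$$
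Then $\lambda^2\le z\le\sqrt{k_1}<Q$. Since $\log D\ll t^2z$, we also have
\begin{equation}\label{room}
DU^{\kappa+1}\le2^k\qquad\text{for }k\ge k_1.
\end{equation}
Call a positive integer \emph{medium} if all its prime factors lie in $(z,Q]$. This includes $1$.

Let $\mathcal K$ be a set of at most $T$ dense scales $k\ge k_1$, any two of which differ by at least $t^3$. We shall prove
\begin{equation}\label{goal}
|\mathcal K|\le320\,t^2T^\sigma e^{F(\sigma)}.
\end{equation}
This suffices. For $\sigma=1/2$ the right-hand side is less than $T-1$, so the restriction $|\mathcal K|\le T$ may be dropped. The dense scales $k\ge k_1$ split into $t^3$ such sets according to their residue modulo $t^3$. The number of smaller scales is at most $k_1+1\le T^\sigma$.

\smallskip
\emph{Step 1: discarding atypical elements.} We go through $k\in\mathcal K$ in increasing order. At each $k$ we shall \emph{select}, in Step~2, at most $t^7e^{t^2}$ moduli, each at most $U$ and rich at scale $k$. Suppose this has been done for the earlier scales. Remove from $A_k$, in turn:
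\begin{enumerate}[(a)]
\item the elements whose $z$-smooth part exceeds $e^{t^2}$ or whose $Q$-smooth part exceeds $U$;
\item the elements whose $Q$-smooth part is not rich at scale $k$;
\item the elements lying in a class which is not thick at scale $k$, modulo some previously selected modulus;
\item the elements with $z$-smooth part $d$, for every $d$ for which fewer than $2^k/(dT^2)$ of them remain.
\end{enumerate}
By Rankin's method, for large $y$ the number of $n\le2^{k+1}$ with $y$-smooth part above $V$ is at most
$$2^{k+1}V^{-1/\log y}\prod_{p\le y}\left(1-p^{-1+1/\log y}\right)^{-1}\ll2^kV^{-1/\log y}\log y.$$
Hence (a) removes $O(2^k/T^2)$ elements. Summing $1/u$ over $u\le U$ and $1/d$ over $d\le e^{t^2}$ shows that (b) and (d) remove $O(t^52^k/T^2)$. At most $Tt^7e^{t^2}\le e^{2t^2}$ moduli have been selected, so (c) removes at most $e^{-t^2}2^k$. The remaining set $A_k^*$ therefore has $|A_k^*|\ge2^k/(2T)$. By (c) and Lemma~\ref{Rich},
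\begin{equation}\label{avoid}
u\nmid b+c\quad\text{for all }b,c\in A_k^*\text{ (possibly equal) and all $u$ selected at a scale }j<k.
\end{equation}

\smallskip
\emph{Step 2: selecting moduli.} For each $d$ that occurs as a $z$-smooth part in $A_k^*$, let $A_k^*(d)$ be the set of elements of $A_k^*$ with that part. Choose a medium integer $g=g_k(d)$ maximising
$$\lambda^{\Omega(g)}\,\#\{a\in A_k^*(d):g\mid a\}.$$
Put $s=\Omega(g)$ and $B_k(d)=\{a\in A_k^*(d):g\mid a\}$. Comparison with $g=1$ gives
\begin{equation}\label{core}
\frac{2^{k+1}}{dg}\ge|B_k(d)|\ge\frac{|A_k^*(d)|}{\lambda^s}\ge\frac{2^k}{\lambda^sdT^2}.
\end{equation}
As $g\ge z^s$, this implies $(z/\lambda)^s\le2T^2$, and so $s\le t$.

The $Q$-smooth part of each $a\in B_k(d)$ has the form $dgv\le U$, where $v$ is medium and has at most $t^5$ prime factors. By maximality, any given prime divides $v$ for at most $|B_k(d)|/\lambda$ elements $a$. Since $t^7\cdot t^5<\lambda$, we can greedily choose $t^7$ elements of $B_k(d)$, with repetition allowed, whose values $v$ are pairwise coprime. We select the corresponding numbers $dgv$. They are rich at scale $k$ by (b), and there are at most $e^{t^2}$ values of $d$, as required. They have the following property.
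\begin{itemize}
\item[($*$)] Given fewer than $t^7$ primes, some modulus $d\,g_k(d)\,v$ selected at scale $k$ has $v$ medium and divisible by none of them.
\end{itemize}

\smallskip
\emph{Step 3: residue classes modulo $D$.} Keep the notation $g=g_k(d)$ and $s=\Omega(g)$. Since $d\le e^{t^2}$, we have $v_p(d)<2t^2$ for all $p$. Thus $\gcd(a,D)=d$ for $a\in A_k^*(d)$. Call a class $r\bmod D$ with $\gcd(r,D)=d$ \emph{heavy} if it contains at least $2^k/(DgT^3)$ elements of $B_k(d)$.

The classes which are not heavy contain altogether at most $2^k/(dgT^3)$ elements of $B_k(d)$. This is at most $|B_k(d)|/2$, by \eqref{core} and $g\ge\lambda^s$. By \eqref{room}, every class contains at most $2^{k+1}/(Dg)$ elements of $B_k(d)$. So the number of heavy classes with $\gcd(r,D)=d$ is at least
$$\frac{Dg\,|B_k(d)|}{2^{k+2}}\ge D\left(\frac z\lambda\right)^s\frac{|A_k^*(d)|}{2^{k+2}}.$$
Choose $s_k\in\{0,\ldots,t\}$ such that the sets $A_k^*(d)$ with $\Omega(g_k(d))=s_k$ contain together at least $2^k/(4tT)$ elements. Let $R_k$ be the set of heavy classes belonging to these $d$. Then $|R_k|/D\ge(z/\lambda)^{s_k}/(16tT)$. As $(z/\lambda)^\sigma\ge t^{13}$, Lemma~\ref{Key} gives
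\begin{equation}\label{large}
\mu(\mathcal W(R_k))\ge\frac{t^{13s_k}}{16t\,T^\sigma}.
\end{equation}

\smallskip
\emph{Step 4: the sets $\mathcal W(R_k)$ overlap little.} Fix $s$ and a $z$-smooth number $W$. We claim that $W\in\mathcal W(R_k)$ for at most $s!\,\kappa^{s+1}$ scales $k\in\mathcal K$ with $s_k=s$.

Suppose not. For each such $k$ choose witnesses $r_k,r_k'\in R_k$ as in Lemma~\ref{Key}, and put $d_k=\gcd(r_k,D)$ and $g_k=g_k(d_k)$. By Lemma~\ref{Sunflower}, there are $\kappa+1$ of these scales, say $j_1<\ldots<j_\kappa<k$, with
$$g_{j_i}=\ell f_i\quad(1\le i\le\kappa),\qquad g_k=\ell f_0,$$
where the $f_i$ are pairwise coprime. Using ($*$), choose successively a modulus
$$u_i=d_{j_i}\ell f_iv_i$$
selected at scale $j_i$, with $v_i$ coprime to $f_1\cdots f_\kappa v_1\cdots v_{i-1}$. This is possible because at most $\kappa t+\kappa t^5<t^7$ primes have to be avoided. The numbers $n_i=f_iv_i\le U$ are pairwise coprime and coprime to $D$.

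Let $B$ be the set of quotients $b/g_k$ with $b\in B_k(d_k)$ and $b\equiv r_k\bmod D$. Define $B'$ in the same way with $r_k'$. Since $g_k$ is coprime to $D$, each of these sets lies in one class modulo $D$. Each lies in an interval of length $2^k/g_k$ and has at least $2^k/(Dg_kT^3)$ elements.

Suppose $n_i\mid x+x'$ for some $x\in B$ and $x'\in B'$. Then $b=g_kx$ and $c=g_kx'$ belong to $A_k^*$ and satisfy $\ell n_i\mid b+c$. Also $d_{j_i}$ divides $\gcd(W,D)$, which divides $b+c$. As $d_{j_i}$ is coprime to $\ell n_i$, we get $u_i\mid b+c$, contrary to \eqref{avoid}.

So for each $i$, one of $B$ and $B'$ meets at most half of the classes modulo $n_i$. One of the two sets does so for at least $\kappa/2=5t$ indices $i$. By \eqref{room}, $D\prod_in_i\le2^k/g_k$. The Chinese remainder theorem now shows that this set has at most
$$2^{1-5t}\frac{2^k}{Dg_k}<\frac{2^k}{Dg_kT^3}$$
elements, because $5\log2>3$. This contradiction proves the claim.

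\smallskip
\emph{Step 5: conclusion.} Let $K_s$ be the number of $k\in\mathcal K$ with $s_k=s$. Sum \eqref{large} over these $k$, and use Step~4 and \eqref{mass}. Since $s!\,\kappa^s\le(10t^2)^s$ for $s\le t$, we get
$$K_s\le s!\,\kappa^{s+1}t^{-13s}\cdot16t\,T^\sigma e^{F(\sigma)}\le2^{-s}\cdot160\,t^2T^\sigma e^{F(\sigma)}.$$
Summing over $s$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of the Theorem, part (ii)]
Let $X$ be large. Put $L=\log_2X-9\log_3X$ and $t=\lfloor\Lambda(L)\rfloor$, and let $\sigma$ be a maximiser for $\Lambda(L)$. By Lemma~\ref{LambdaSize}, $L\le t\le L\log L$ and $\sigma\ge1/\log t$. Since $\sigma t+F(\sigma)\le L$, the Proposition shows that at most $t^6e^L$ scales are dense.

Call $x\le X$ exceptional if $x\le X^{1/\log_2X}$, or if $x\in(2^k,2^{k+1}]$ and one of the scales $k-2t,\ldots,k$ is dense. The integral of $1/x$ over the exceptional $x\ge1$ is
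$$\ll\frac{\log X}{\log_2X}+t^7e^L\ll\frac{\log X}{\log_2X}.$$
If $x\le X$ is not exceptional and $x\in(2^k,2^{k+1}]$, then $k\ge2t$ and
$$A(x)\le2^{k-2t}+\sum_{j=k-2t}^k\frac{2^j}T\le3xe^{-t}.$$
For such $x$ we also have $L\le\log_2x\le L+O(\log_3x)$. So \eqref{Lipschitz} gives
$$t\ge\Lambda(\log_2x)-O\left(\frac{(\log_3x)^2}{\log_4x}\right).$$
Hence, for a suitable absolute $C$, the inequality in (ii) can fail in $[1,X]$ only at exceptional $x$. Letting $X\to\infty$ completes the proof.
\end{proof}

As a by-product, the Proposition with $\sigma=\varepsilon/2$ shows that $\sum_k(|A_k|/2^k)^\varepsilon$ is bounded in terms of $\varepsilon$ alone, for every $0<\varepsilon\le1$. The case $\varepsilon=1$ gives $\sum_{a\in A}1/a\ll1$.

The gap between (i) and (ii) comes from the factors $L^{C_0}$ in Lemma~\ref{Words} and $t^6$ in the Proposition. Closing it would in particular require control of the equation $b+c=ma$ when $a$ and $b$ lie at nearby scales, where Lemma~\ref{Rich} says nothing.

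\begin{thebibliography}{99}

\bibitem{AB} T. Adamczewski and T. F. Bloom, \emph{FrontierMath Erd\H{o}s}, arXiv:2609.25050 (2026).

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. (2) \textbf{194} (2021), 795--815.

\bibitem{Baier} S. Baier, \emph{A note on $\mathcal P$-sets}, Integers \textbf{4} (2004), A13.

\bibitem{Bedert} B. Bedert, \emph{On a problem of Erd\H{o}s and S\'ark\"ozy about sequences with no term dividing the sum of two larger terms}, arXiv:2301.07065 (2023).

\bibitem{Bloom} T. F. Bloom, \emph{Erd\H{o}s Problem \#12}, with discussion thread, \url{https://www.erdosproblems.com/12}.

\bibitem{EP} C. Elsholtz and S. Planitzer, \emph{On Erd\H{o}s and S\'ark\"ozy's sequences with Property P}, Monatsh. Math. \textbf{182} (2017), 565--575; arXiv:1609.07935.

\bibitem{ER} P. Erd\H{o}s and R. Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. \textbf{35} (1960), 85--90.

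\bibitem{ES} P. Erd\H{o}s and A. S\'ark\"ozy, \emph{On the divisibility properties of sequences of integers}, Proc. London Math. Soc. (3) \textbf{21} (1970), 97--101.

\bibitem{Feller} W. Feller, \emph{An introduction to probability theory and its applications}, Vol.~II, 2nd ed., Wiley, 1971.

\bibitem{HT} A. Hildebrand and G. Tenenbaum, \emph{On integers free of large prime factors}, Trans. Amer. Math. Soc. \textbf{296} (1986), 265--290.

\bibitem{MP} G. Martin and C. Pomerance, \emph{Primitive sets with large counting functions}, Publ. Math. Debrecen \textbf{79} (2011), 521--530.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The large sieve}, Mathematika \textbf{20} (1973), 119--134.

\bibitem{Pajor} A. Pajor, \emph{Sous-espaces $\ell_1^n$ des espaces de Banach}, Hermann, Paris, 1985.

\bibitem{Schoen} T. Schoen, \emph{On a problem of Erd\H{o}s and S\'ark\"ozy}, J. Combin. Theory Ser. A \textbf{94} (2001), 191--195.

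\bibitem{Tsoukalas} G. Tsoukalas et al., \emph{Advancing mathematics research with AI-driven formal proof search}, preprint (2026).

\bibitem{Tuza} Zs. Tuza, \emph{Inequalities for two set systems with prescribed intersections}, Graphs Combin. \textbf{3} (1987), 75--80.

\end{thebibliography}

\end{document}
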